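\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\aA}{\mathcal A}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\sS}{\mathcal S}
\newcommand{\UU}{\mathcal U}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\wto}{\rightharpoonup}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\begin{document}
\title{Global approximate controllability for semilinear wave equations from an arbitrary open set}
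\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We prove global controllability results for defocusing subcritical wave equations in dimensions two and three without the geometric control condition. On a closed manifold or a convex domain, any state can be steered to an equilibrium, approximately in $H^s\times H^{s-1}$ for all $s<1$, by a control supported in any given open set. The nonlinearity need not be analytic, or even differentiable. If it behaves like $|u|^{p-1}u$ at infinity, as in the cubic case, then on any compact manifold with or without boundary the equation is approximately controllable between arbitrary states in the energy space, in a time independent of the data.}

\tableofcontents

\section{Introduction}
The subject of this paper is the control system
\begin{align}
u_{tt}-\Delta u+\mu u+f(u)&=1_\omega(x)h(t,x),\quad x\in M,\label{E:1}\\
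u|_{\partial M}&=0,\label{E:2}\\
(u,u_t)|_{t=0}&=U_0.\label{E:3}
\end{align}
Here $M$ is a smooth compact connected Riemannian manifold of dimension $d\in\{2,3\}$, possibly with boundary, and $\omega\subset M$ is a non-empty open set. The constant $\mu\ge0$ is positive if $\partial M=\emptyset$, and $f$ is defocusing and energy-subcritical. We allow open sets of geodesics that never meet $\omega$. Theorem~\ref{T:A} shows that, for every such $f$, any state can be steered weakly to an equilibrium. Theorem~\ref{T:B} shows that, for power-like $f$, any state can be steered close to any other in the energy norm.

The linear wave equation is approximately controllable from every open set. By duality, this is the unique continuation theorem of Holmgren, extended to smooth coefficients by Robbiano \cite{Rob} and Tataru \cite{Tat}. To our knowledge, whether the same holds for semilinear equations has been open, even for $f(u)=u^3$ and the target zero. The known global results need geometric assumptions. Dehman, Lebeau and Zuazua \cite{DLZ} prove exact controllability in large time from a neighborhood of the boundary. Joly and Laurent \cite{JL1} need only the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}, but assume that $f$ is analytic; see also Laurent and Loyola \cite{LL1,LL2}. The closest result is \cite{JL2}, where Joly and Laurent stabilize the equation, in the energy norm, on some surfaces with trapped geodesics. They assume that the damped linear semigroup decays at an integrable rate, which allows only weak trapping. They also need analyticity of $f$ or a pseudoconvex foliation.

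All these proofs use unique continuation for $u_t$, which solves a wave equation with the time-dependent potential $f'(u)$. For general smooth potentials this property is false, as shown by Alinhac and Baouendi \cite{AB} and, for real potentials and all times, by Liao, L\"u and Zhang \cite{LLZ}.

We avoid this obstacle with the scheme introduced by Nersesyan \cite{Ner} for the bilinear Schr\"odinger equation. He does not require a Lyapunov function to decrease along trajectories. Instead, he uses two facts:
\begin{enumerate}
\item[$\bullet$] the Lyapunov function attains its minimum on the closure of the reachable set in a weaker topology;
\item[$\bullet$] away from the target, the first variation of its \emph{final} value is non-zero, so some control lowers that value.
\end{enumerate}
For \eqref{E:1} we take the energy. The ordinary first variation gives only $u_t=0$ in $\omega$. However, the scheme lets the energy become very large at intermediate times. We use this freedom to send many thin random beams from $\omega$ and to absorb them when they return to $\omega$. On the way they average the nonlinearity, and so act as a force outside $\omega$. The first variation with respect to this force is an integral along geodesics. We localize it by sending two pulses in opposite directions along the same geodesic, since these meet only once. For power-like $f$ the forces can be made arbitrarily large, which leads to the second theorem.

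Several ingredients have precedents. Oscillating controls that generate new forces through the nonlinearity go back to Agrachev and Sarychev \cite{AS}; see \cite{BDP} for wave equations with controls that are not localized. The effect of oscillations on a mean field is classical in nonlinear geometric optics \cite{Rau}. Nonlinear interactions serve as artificial sources in the work of Kurylev, Lassas and Uhlmann \cite{KLU} on inverse problems. The weight \eqref{E:kappa} below is similar to that of the Jacobi weighted ray transform of Feizmohammadi and Oksanen \cite{FO}.

For general $f$ we obtain neither convergence in the energy norm nor arbitrary targets, and on manifolds with boundary we need Condition~\ref{C:vis}. For power-like $f$ there is no such restriction, but we do not determine the optimal control time.

\bigskip\noindent\textbf{Notation}

\medskip\noindent
Let $\aA=-\Delta+\mu$ with the Dirichlet condition, and $P=\partial_t^2+\aA$. The energy space $X=H_0^1\times L^2$ has the norm $\|(u_0,u_1)\|_X^2=\|\aA^{1/2}u_0\|_{L^2}^2+\|u_1\|_{L^2}^2$. We set
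$$
F(z)=\int_0^zf,\qquad E(u_0,u_1)=\frac12\|(u_0,u_1)\|_X^2+\int_MF(u_0).
$$
Given $T>0$, we write $Q=(0,T)\times M$ and $L^aL^b=L^a(0,T;L^b(M))$. The norm of $L^2(Q)$ is $\|\cdot\|$, and $L^2_\omega$ is the subspace of functions vanishing for $x\notin\omega$. Weak convergence is denoted by $\wto$.

\section{Main results}
\subsection{Controllability to an equilibrium and between states}
The following condition is assumed throughout.

\begin{condition}\label{C:f}
We have $f(0)=0$, the function $F$ is bounded below, and
$$
|f(z)-f(z')|\le C|z-z'|(1+|z|+|z'|)^{p-1},
$$
where $1<p<\infty$ if $d=2$ and $1<p<5$ if $d=3$.
\end{condition}

Let $Y=L^pL^{2p}\cap L^{\max(2,2p-2)}(Q)$. For some $\bar p>p$, the solution operator of the linear equation $Pv=g$ is
\begin{equation}\label{E:lin}
\text{bounded from $X\times L^1L^2$ to $L^{\bar p}L^{2p}$, and compact into $Y$.}
\end{equation}
This follows by interpolation from compactness in $C([0,T],L^2)$, Sobolev embedding and, for $d=3$, the $L^5L^{10}$ Strichartz estimate \cite[Theorem 1.1]{BSS}. By H\"older's inequality,
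\begin{equation}\label{E:lip}
\text{$f:L^pL^{2p}\to L^1L^2$ is Lipschitz on bounded sets.}
\end{equation}

\begin{lemma}\label{L:wp}
For $U_0\in X$ and $g\in L^2(Q)$, the equation $Pu+f(u)=g$ with \eqref{E:2}, \eqref{E:3} has a unique solution $u\in Y$ with $\UU_t(U_0,g):=(u,u_t)(t)\in C([0,T],X)$. The solution map is Lipschitz on bounded sets, and
\begin{equation}\label{E:en}
E(\UU_T(U_0,g))-E(U_0)=\int_Qg\,u_t.
\end{equation}
If the data $(U_0,g)$ converge weakly, then the solutions converge strongly in $Y$, and weakly in $X$ at each time.
\end{lemma}
The first two assertions are standard consequences of \eqref{E:lin} and \eqref{E:lip}; see \cite{DLZ,JL1}. For the last one, the solutions are precompact in $Y$ by \eqref{E:lin}, and each limit point solves the limiting problem by \eqref{E:lip}.

A \emph{broken geodesic} is a unit-speed curve with interior endpoints which is a geodesic in the interior of $M$ and meets $\partial M$ in finitely many transversal reflections.

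\begin{condition}\label{C:vis}
Almost every point of $M$ can be joined to $\omega$ by a broken geodesic.
\end{condition}
This holds for \emph{every} non-empty open $\omega$ if $\partial M=\emptyset$ or if $M$ is a convex domain in $\R^d$. An \emph{equilibrium} is a state $(u_*,0)\in X$ with $\aA u_*+f(u_*)=0$.

\begin{theorem}\label{T:A}
Under Conditions \ref{C:f} and \ref{C:vis}, for any $U_0\in X$ there are an equilibrium $U_*$, times $T_n$ and controls $h_n\in L^2((0,T_n)\times\omega)$ such that
$$
\UU_{T_n}(U_0,h_n)\wto U_*\ \text{ in }X,\qquad E(\UU_{T_n}(U_0,h_n))\le E(U_0).
$$
In particular, the convergence is strong in $H^s\times H^{s-1}$ for every $s<1$.
\end{theorem}

The second theorem has no geometric hypothesis.

\begin{theorem}\label{T:B}
Assume Condition \ref{C:f}, and suppose that $f(z)/(|z|^{p-1}z)\to c_0>0$ as $|z|\to\infty$. For any non-empty open set $\omega\subset M$ there is $T_0>0$ with the following property. For all $T>T_0$, $U_0,U_1\in X$ and $\delta>0$ there is $h\in L^2_\omega$ such that
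$$
\|\UU_T(U_0,h)-U_1\|_X<\delta.
$$
\end{theorem}
Its proof, in Subsection \ref{S:B}, does not use Theorem \ref{T:A} or Proposition \ref{P:desc}.

\begin{proof}[Proof of Theorem \ref{T:A}]
Call $U\in X$ \emph{recurrent} if $\UU_{t_k}(U,0)\wto U$ for some $t_k\to\infty$. The next proposition is established in Subsection \ref{S:desc}.

\begin{proposition}\label{P:desc}
Under Conditions \ref{C:f} and \ref{C:vis}, let $U$ be a recurrent state that is not an equilibrium. Then $E(\UU_T(U,h))<E(U)$ for some $T>0$ and $h\in L^2_\omega$.
\end{proposition}

Let $\RR$ be the set of states $\UU_T(U_0,h)$, with $T\ge0$ and $h\in L^2_\omega$, whose energy is at most $E(U_0)$. It is bounded, so its weak closure $\KK$ is compact and metrizable in the weak topology. The term $\int F(u_0)$ is weakly continuous on bounded sets. Hence $E$ attains its minimum over $\KK$ on a weakly compact set $\KK_0$. By Lemma \ref{L:wp}, the map $\UU_1(\cdot,0)$ is weakly continuous and sends $\KK_0$ into itself. Birkhoff's recurrence theorem gives a recurrent point $U\in\KK_0$.

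Suppose that $U$ is not an equilibrium. Take $T,h$ from Proposition \ref{P:desc}, and $V_n\in\RR$ with $V_n\wto U$. Then $\UU_T(V_n,h)\wto\UU_T(U,h)$, and by \eqref{E:en},
$$
E(\UU_T(V_n,h))-E(V_n)\to E(\UU_T(U,h))-E(U)<0.
$$
Thus $\UU_T(V_n,h)\in\RR$ for large $n$, and $\UU_T(U,h)\in\KK$. This contradicts the minimality of $E(U)$. So $\KK$ contains an equilibrium.
\end{proof}

\subsection{Forces created by random packets}\label{S:pack}
A \emph{ray} is a broken geodesic $\gamma_0:[0,L]\to M$ with both ends in $\omega$ which has no normal reflection and does not pass twice through a point with the same velocity. It cannot retrace itself, so it has finitely many self-intersections. Nearby broken geodesics of length $L$ are also rays.

Consider those whose initial vectors lie in a small disc transversal to the geodesic flow. They form a \emph{bundle} $\Gamma$, which we identify with a ball in $\R^{2d-2}$. Bundles are always taken small enough for the construction in Section \ref{S:con}. The reflection times cut $\Gamma\times[0,L]$ into finitely many pieces, and \emph{piecewise smooth} means smooth on the closure of each piece. On each piece, $\pi(\gamma,s)=\gamma(s)$ is a submersion. The set $O_\Gamma=\pi(\Gamma\times(0,L))$ is open in $M$, also at boundary points, by transversality.

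For a bounded function $k(\gamma,s)$, let $\pi_*k$ be the density of the image of $k\dd\gamma\dd s$ under $\pi$. It is bounded. Since $\partial_s\pi\neq0$, the $(d-1)$-dimensional fibers of $\pi$ are immersed in $\Gamma$. Therefore
\begin{equation}\label{E:dens}
|\pi_*k|\le Cr^{d-1}\sup|k|\quad\text{if $k=0$ for $\gamma$ outside a ball of radius $r$.}
\end{equation}

\begin{lemma}\label{L:cov}
Countably many sets $O_\Gamma$ cover almost all points that can be joined to $\omega$ by a broken geodesic.
\end{lemma}
\begin{proof}
The billiard flow is defined for all times on a set of full measure in the unit sphere bundle, and it preserves the Liouville measure \cite[Chapter 6]{CFS}. Almost no orbit has a normal reflection. By Poincar\'e recurrence, almost every orbit that meets $\omega$ does so at arbitrarily large positive and negative times. If $x$ can be joined to $\omega$, an open set of directions at $x$ leads to $\omega$. By Fubini's theorem, almost every such $x$ lies on an orbit with these properties. A piece of this orbit, shorter than a period if the orbit is periodic, is a ray through $x$. Lindel\"of's theorem completes the proof.
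\end{proof}

Fix a bundle $\Gamma$, a time $T>12L$ and a probability density $q\in C_0^\infty(\Gamma)$. Let $\gamma$ be a random ray with density $q$. Let $\theta=(\theta_+,\theta_-)$ be an independent uniform pair of angles, whose law we denote by $\mathrm d\theta$. A parameter $r$ tends to zero along a sequence and is usually omitted from the notation. Set
$$
m=r^{d-1},\qquad\rho(x)=(1+\dist(x,\gamma)/r)^{-d}.
$$
A ray passing within $\delta$ of $x$ spends a time at least $\delta$ in the ball of radius $2\delta$ about $x$. As $\pi_*q$ is bounded, this event has probability $O(\delta^{d-1})$. The $\delta$-neighborhood of a ray also has volume $O(\delta^{d-1})$. Hence
\begin{equation}\label{E:rho}
\E\rho(x)\le Cm,\qquad\int_M\rho\le Cm.
\end{equation}

Let $\sS g\in X$ be the state at time $T$ of the solution of $Pv=g$ with zero initial data. For $\eta>0$, put
\begin{equation}\label{E:semi}
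[g]_\eta^2=\min_{h\in L^2_\omega}\bigl(\|\sS(g-h)\|_X^2+\eta\|h\|^2\bigr).
\end{equation}
The minimizer is a bounded linear function of $g$. Thus $[\cdot]_\eta$ is a Hilbert seminorm, and $[g]_\eta\le C\|g\|$. A family $g=g_r$ with $\|g\|^2=O(m)$ is \emph{removable} if
$$
\lim_{\eta\to0}\limsup_{r\to0}m^{-1}[g]_\eta^2=0.
$$
A \emph{test function} is a continuous function $\Phi(t,x,z)$ on $\overline Q\times\R$ with $|\Phi|\le C|z|$ for bounded $z$. A \emph{packet} is a family of real functions $b,e$ on $Q$, depending on $r,\gamma,\theta$, such that $b\in C_0^\infty((0,T),H^2\cap H_0^1)$ and the following hold.
\begin{enumerate}
\item[(i)] $|b|+|e|\le C\rho^2$.
\item[(ii)] For fixed $(\gamma,\theta)$ and any test function $\Phi$, the families $e$ and $\Phi(t,x,b)$ are removable.
\item[(iii)] There is a \emph{profile} $B(t,\gamma,s,y,\theta)$, $y\in\dot\gamma(s)^\perp$, with $|B|\le C(1+|y|)^{-2d}$, such that $m^{-1}\E\int_Q\Phi(t,x,b)\to\int_Q\MM\Phi$ for any test function, where
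$$
\MM\Phi(t,\cdot)=\pi_*\Bigl(q(\gamma)\iint\Phi(t,\gamma(s),B)\dd\theta\dd y\Bigr).
$$
\end{enumerate}
The realizations of $Pb-e$ are called the \emph{forces} of the packet.

We also apply $\MM$ to $\Phi_{w,A}(t,x,z)=f(w+Az)-f(w)$, where $w\in Y$ and $A\ge1$. For bounded $z$,
\begin{equation}\label{E:cont}
|\Phi_{w,A}-\Phi_{w',A}|\le C_A|z|^{1/2}\min(1,|w-w'|)^{1/2}(1+|w|+|w'|)^{p-1}.
\end{equation}
The coefficient of $|z|^{1/2}$ tends to zero in $L^2(Q)$ as $w'\to w$ in $Y$. In particular, $w\mapsto\MM\Phi_{w,A}$ is continuous from $Y$ to $L^2(Q)$.

The next proposition describes the effect of $\e/m$ independent copies of a packet, each with amplitude $A$. It is proved in Section \ref{S:av}.

\begin{proposition}\label{P:av}
Given a packet, $U_0\in X$ and $g\in L^2(Q)$, there is $\e_0>0$ with the following property. Let $0<\e\le\e_0$, $A\ge1$ and $\e A^p\le1$. Then there is $G\in L^2(Q)$, $\|G\|\le C$, such that the solution $w$ with data $(U_0,g-G)$ and the function $\Lambda=A(A+|w|)^{p-1}$ satisfy:
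\begin{enumerate}
\item[(a)] $|G-\e\MM\Phi_{w,A}-\e A\bar e|\le C\e^2\Lambda$, where $|\bar e|\le C$, and $\bar e=0$ if $\E e=0$;
\item[(b)] there are $k_n$ in the linear span of $L^2_\omega$ and the forces of the packet such that
$$
Z_n:=\UU_T(U_0,g+k_n)-\UU_T(U_0,g-G)\wto0,\qquad\limsup_n\|Z_n\|_X\le C\e\|\Lambda\|.
$$
\end{enumerate}
The constant $C$ does not depend on $U_0,g,\e,A$.
\end{proposition}

Two kinds of packets are constructed in Section \ref{S:con}. From now on, $\chi_\pm$ denote real functions in $C_0^\infty((5L,T-5L))$.

\begin{lemma}\label{L:opt}
There are a complex function $a(\gamma,s)$, non-zero for $0<s<L$, and positive definite quadratic forms $\Xi=\Xi_{\gamma,s}$, both piecewise smooth and depending only on $\Gamma$, with the following property. For any $q$, $\chi_\pm$ and $c\in\C$ there is a packet with forces in $L^2_\omega$, with $\E e=0$, and with profile
$$
B=\sum_\pm\chi_\pm(t\mp s)\Re\Bigl[a(\gamma,s)\bigl(e^{i\theta_\pm-\Xi(y)}+c\,e^{2i\theta_\pm-2\Xi(y)}\bigr)\Bigr].
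$$
\end{lemma}

\begin{lemma}\label{L:slow}
Let $\kappa(\gamma,s)$ be real, piecewise smooth and zero near $s=0,L$. Let $(\gamma_0,s_0)\in\Gamma\times(0,L)$ and $\gamma_0(s_0)\notin\partial M$. There are $\psi\in C_0^\infty(\R^{2d-2})$ and functions $W_{\gamma,s}(y)$ such that
$$
\int|W_{\gamma,s}|^{p-1}W_{\gamma,s}\dd y\neq0\quad\text{for $(\gamma,s)$ near $(\gamma_0,s_0)$,}
$$
and such that, for any $q$ and $\chi=\chi_+(t-s)+\chi_-(t+s)$, there is a packet with
$$
Pb-e=r^{-d-1}\pi_*\Bigl(\psi\Bigl(\frac{\cdot-\gamma}{r}\Bigr)\kappa\chi\Bigr),\qquad B=\kappa\chi W_{\gamma,s}(y).
$$
\end{lemma}

The last lemma expresses the fact that two opposite pulses meet only once.

\begin{lemma}\label{L:cross}
Let $K(t,\gamma,s;\alpha,\beta)$ be continuous in $(\alpha,\beta)\in\R^2$ and dominated, for bounded $(\alpha,\beta)$, by an integrable function of $(t,\gamma,s)$. Suppose that
$$
\int q(\gamma)K\bigl(t,\gamma,s;\chi_+(t-s),\chi_-(t+s)\bigr)\dd t\dd\gamma\dd s=0
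$$
for all $q,\chi_\pm$. Then, for almost all $(t,\gamma,s)$ with $6L<t<T-6L$,
$$
K(\alpha,\beta)-K(\alpha,0)-K(0,\beta)+K(0,0)=0\quad\text{for all }\alpha,\beta.
$$
\end{lemma}
\begin{proof}
The mixed difference $K'$ on the left satisfies the same integral identity, and it vanishes when $\alpha\beta=0$. Let $\chi_+$ and $\chi_-$ converge boundedly to $\alpha1_{I_+}$ and $\beta1_{I_-}$, where $I_\pm\subset(5L,T-5L)$ are intervals. Then the integral of $qK'(\alpha,\beta)$ over $\{t-s\in I_+,\ t+s\in I_-\}$ is zero. Hence $K'(\alpha,\beta)=0$ almost everywhere for rational $\alpha,\beta$, and continuity gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{P:desc}}\label{S:desc}
Let $U$ be recurrent, and suppose that
\begin{equation}\label{E:pass}
E(\UU_T(U,h))\ge E(U)\quad\text{for all $T>0$ and $h\in L^2_\omega$.}
\end{equation}
Let $u$ be the solution issued from $U$ with zero control. We must show that $u_t=0$.

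\medskip\textbf{Step 1.} Suppose first that $f$ is a polynomial of degree at most three. As $F$ is bounded below, either $f$ is cubic with positive leading coefficient or $f(z)=cz$ with $c\ge0$.

In the cubic case, Theorem \ref{T:B} and \eqref{E:pass} show that $U$ minimizes $E$ on $X$, so it is an equilibrium. In the linear case, replace $h$ by $\sigma h$ in \eqref{E:pass} and differentiate at $\sigma=0$. By \eqref{E:en}, $u_t=0$ on $(0,\infty)\times\omega$. Each time-harmonic component of $u_t$ is then an eigenfunction of $\aA$ vanishing on $\omega$, and hence is zero.

In the remaining steps $f$ is not a polynomial of degree at most three.

\medskip\textbf{Step 2.} Apply Proposition \ref{P:av} with $U_0=U$, $g=0$ and $A=1$ to the packet of Lemma \ref{L:opt} with $c=0$. Then $k_n\in L^2_\omega$ and $\|G\|=O(\e)$. Thus $w\to u$ in $Y$ and $w_t\to u_t$ in $L^2(Q)$ as $\e\to0$. For $Z_n\wto0$ we have $E(V+Z_n)=E(V)+\frac12\|Z_n\|_X^2+o(1)$. Therefore \eqref{E:pass} and \eqref{E:en} give
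$$
0\le-\int_QG\,w_t+O(\e^2)=-\e\int_Qu_t\,\MM\Phi_{u,1}+o(\e).
$$
So $\int_Qu_t\,\MM\Phi_{u,1}\le0$. The same holds for the translates $\chi_\pm(\cdot-\tau)$, $\tau\ge0$, on the interval $(0,T+\tau)$. In other words, the $C^1$ function
$$
I(\tau)=\int_Q\MM\bigl[F(u(t+\tau,x)+z)-F(u(t+\tau,x))\bigr]
$$
is non-increasing. By recurrence and Lemma \ref{L:wp}, $I(t_k)\to I(0)$. Hence $I$ is constant, and
\begin{equation}\label{E:first}
\int_Qu_t\,\MM\Phi_{u,1}=0\quad\text{for all $\Gamma,T,q,\chi_\pm$.}
\end{equation}

For $z\in\R$, put
$$
j_z(\alpha,\beta)=\int_{\R^{d-1}}\!\int\bigl[f\bigl(z+e^{-|y|^2}(\alpha\cos\theta_++\beta\cos\theta_-)\bigr)-f(z)\bigr]\dd\theta\dd y.
$$
Let $\mathcal Z$ be the set of $z$ such that $j_z(\alpha,\beta)=j_z(\alpha,0)+j_z(0,\beta)$ for all $\alpha,\beta$. We apply Lemma \ref{L:cross} to \eqref{E:first}. A linear change of $y$, a shift of $\theta$ and a rescaling of $\alpha,\beta$ remove $\Xi$ and $a$. Since $\pi$ is a submersion, we obtain
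\begin{equation}\label{E:alt}
u_t=0\ \text{ or }\ u\in\mathcal Z\quad\text{almost everywhere in $(6L,\infty)\times O_\Gamma$.}
\end{equation}

\medskip\textbf{Step 3.} We claim that $\mathcal Z$ is at most countable. Let $z\in\mathcal Z$, let $\xi$ be a standard Gaussian variable, and for $\sigma\ge0$ set
$$
g(\sigma)=\E f(z+\sqrt\sigma\,\xi)-f(z),\qquad J(\sigma)=\int_{\R^{d-1}}g(\sigma e^{-2|y|^2})\dd y.
$$
Average the identity defining $\mathcal Z$ over independent Rayleigh variables $\alpha,\beta$, chosen so that $\alpha\cos\theta_+$ and $\beta\cos\theta_-$ are Gaussian with variances $\sigma$ and $\sigma'$. This gives $J(\sigma+\sigma')=J(\sigma)+J(\sigma')$. As $J$ is continuous, it is linear.

For a suitable constant $c$, the function $\phi(\tau)=g(e^{-2\tau})-ce^{-2\tau}$ therefore satisfies $\int\phi(\tau+|y|^2)\dd y=0$ for all $\tau\in\R$. It decays exponentially at $+\infty$. Applying the same integral operator once more and using polar coordinates in $\R^{2d-2}$, we get
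$$
\int_\tau^\infty\phi(\sigma)(\sigma-\tau)^{d-2}\dd\sigma=0.
$$
Differentiation gives $\phi=0$, so $g$ is linear. By the heat equation, $g''(1)=\frac14f_1^{(4)}(z)$, where $f_1=\E f(\cdot+\xi)$ is an entire function. Thus $\mathcal Z$ consists of zeros of $f_1^{(4)}$. If $f_1^{(4)}$ vanished identically, the Fourier transform would give $f^{(4)}=0$, which is excluded. This proves the claim.

The gradient of an $H^1$ function vanishes almost everywhere on each level set. So \eqref{E:alt} yields $u_t=0$ in $(6L,\infty)\times O_\Gamma$. Since $u_t(t+t_k)\wto u_t(t)$, this extends to all $t\ge0$. By Lemma \ref{L:cov} and Condition \ref{C:vis}, $u_t=0$ everywhere. \qed

\subsection{Proof of Theorem \ref{T:B}}\label{S:B}
Let $\HH=\HH_T(\omega)$ be the set of $k\in L^2(Q)$ such that, for all $U_0\in X$, $g\in L^2(Q)$ and $\alpha\in\R$,
$$
\UU_T(U_0,g+\alpha k)\in\overline{\{\UU_T(U_0,g+h):h\in L^2_\omega\}},
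$$
the closure being taken in the norm of $X$. Because $g$ is arbitrary, two such forces can be replaced one after the other. So $\HH$ is a linear space containing $L^2_\omega$. It is closed by Lemma \ref{L:wp}. Put $f_\infty(z)=c_0|z|^{p-1}z$.

\medskip\textbf{Step 1.} We show that if the forces of a packet lie in $\HH$, then $g_*:=\MM f_\infty\in\HH$.

Fix $U_0$, $g$ and $\sigma\in(0,1]$. Apply Proposition \ref{P:av} with $\e=\sigma A^{-p}$ and let $A\to\infty$. The solutions $w$ stay bounded in $Y$, so $(1+|w|/A)^{p-1}\to1$ in $L^2(Q)$. In particular, $\e\|\Lambda\|\to\sigma|Q|^{1/2}$. For bounded $z$,
$$
|A^{-p}\Phi_{w,A}-f_\infty|\le C|z|(1+|w|/A)^{p-1}.
$$
Also $A^{-p}f(A\,\cdot)\to f_\infty$ locally uniformly. Hence the supremum of the left side over bounded $z$ tends to zero in measure, and so in $L^2(Q)$. Taking the geometric mean of these two bounds and using (a), we find that $G\to\sigma g_*$ in $L^2(Q)$. By (b), for any $V\in X$ there is then $k\in\HH$ such that
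\begin{equation}\label{E:step}
Z=\UU_T(U_0,g+k)-\UU_T(U_0,g-\sigma g_*)\ \text{ satisfies }\ \|Z\|_X\le C\sigma,\ \ |(Z,V)_X|\le\sigma^2.
\end{equation}
Here $C$ is independent of $U_0,g,\sigma,V$.

Now let $\sigma=1/n$. We choose $k_1,\dots,k_n\in\HH$ successively and set
$$
V_j=\UU_T\bigl(U_0,\,g-(1-j\sigma)g_*+k_1+\dots+k_j\bigr),\qquad0\le j\le n.
$$
To choose $k_j$, use \eqref{E:step} with $V=V_{j-1}-V_0$ and with $g$ replaced by $g-(1-j\sigma)g_*+k_1+\dots+k_{j-1}$. Then $Z=V_j-V_{j-1}$, and summation gives $\|V_n-V_0\|_X^2\le(C^2+2)/n$. As $k_1+\dots+k_n\in\HH$ and $n$ is arbitrary, the defining property of $\HH$ holds for $g_*$ with $\alpha=-1$. A real multiple of a packet is a packet, and $f_\infty$ is odd and homogeneous. So the property holds for every $\alpha$.

\medskip\textbf{Step 2.} Apply Step 1 to the packets of Lemma \ref{L:opt} in which one of $\chi_\pm$ is zero. Replace $c$ by $\tau c$ and differentiate $\MM f_\infty$ at $\tau=0$. The derivative lies in $\HH$. We have
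\begin{multline*}
\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}\iint f_\infty\bigl(\Re[a(e^{i\theta_\pm-\Xi}+\tau c\,e^{2i\theta_\pm-2\Xi})]\bigr)\dd\theta\dd y\\
=\kappa_c\,\frac{c_0p}{2\pi}\int_0^{2\pi}|\cos\vartheta|^{p-1}\cos2\vartheta\dd\vartheta,
\end{multline*}
where
\begin{equation}\label{E:kappa}
\kappa_c(\gamma,s)=|a|^{p-1}\Re(c\bar a)\int e^{-(p+1)\Xi(y)}\dd y.
\end{equation}
The integral in $\vartheta$ is positive because $p>1$. The functions $|\chi_\pm|^{p-1}\chi_\pm$ approximate uniformly any element of $C_0^\infty((5L,T-5L))$. By linearity and closedness,
\begin{equation}\label{E:one}
\pi_*\bigl(q(\gamma)\kappa(\gamma,s)\chi_\pm(t\mp s)\bigr)\in\HH\quad\text{for all $q\in C_0^\infty(\Gamma)$ and all $\chi_\pm$,}
\end{equation}
with $\kappa=\kappa_c$. Since $L^2_\omega\subset\HH$, this remains true if we cut off $\kappa_c$ close to $s=0,L$.

\medskip\textbf{Step 3.} Let $\zeta\in L^2(Q)$ be orthogonal to $\HH$. Take $(\gamma_0,s_0)\in\Gamma\times(0,L)$ with $\gamma_0(s_0)\notin\partial M$. Choose $c$ and the cut-off so that $\kappa(\gamma_0,s_0)\ne0$. By \eqref{E:one}, the packets of Lemma \ref{L:slow} have their forces in $\HH$. Step 1 gives
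$$
\int q(\gamma)\,\zeta(t,\gamma(s))\,\nu(\gamma,s)\,f_\infty\bigl(\chi_+(t-s)+\chi_-(t+s)\bigr)\dd t\dd\gamma\dd s=0,
$$
where $\nu=|\kappa|^{p-1}\kappa\int|W|^{p-1}W\dd y$ is non-zero near $(\gamma_0,s_0)$. Since $f_\infty(2)\ne2f_\infty(1)$, Lemma \ref{L:cross} shows that $\zeta(t,\gamma(s))=0$ for almost all $t\in(6L,T-6L)$ and $(\gamma,s)$ near $(\gamma_0,s_0)$. Varying $(\gamma_0,s_0)$, we conclude that
\begin{equation}\label{E:two}
L^2((6L,T-6L)\times O_\Gamma)\subset\HH_T(\omega).
\end{equation}

\medskip\textbf{Step 4.} For open sets $O,O'\subset M$, say that $O$ \emph{controls} $O'$ if there is $\tau\ge0$ such that $L^2((\tau,T-\tau)\times O')\subset\HH_T(O)$ for all $T>2\tau$. A finite union of sets controlled by $O$ is controlled by $O$.

The relation is transitive. Indeed, suppose that $O'$ controls $O''$ with delay $\tau'$. A force in $(\tau+\tau',T-\tau-\tau')\times O''$ can first be replaced, on the interval $(\tau,T-\tau)$, by a force in $O'$. This changes the state arbitrarily little at time $T-\tau$, and hence at time $T$. The new force lies in $\HH_T(O)$.

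Let $\Omega$ be the union of all sets controlled by $\omega$. Inclusion \eqref{E:two} holds for any control region. By transitivity, $O_\Gamma\subset\Omega$ for a small bundle around any ray whose ends lie in $\Omega$.

Let $x\in\overline\Omega$ be an interior point of $M$. A small geodesically convex ball around $x$ meets a set controlled by $\omega$. By Lemma \ref{L:cov} applied to that set, almost every point of the ball lies in $\Omega$. So some short geodesic with midpoint $x$ has both ends in $\Omega$, and $x\in\Omega$. By connectedness, $\Omega$ contains the interior of $M$. Each boundary point is the reflection point of a short ray with interior ends. Hence $\Omega=M$, and by compactness $\omega$ controls $M$, with some delay $\tau$.

Let $T>T_0:=2\tau$. Let $v_0,v_1$ solve $Pv=0$, with state $U_0$ at time $0$ and state $U_1$ at time $T$, respectively. Let $\phi(t)$ be smooth, equal to $0$ for $t\le\tau$ and to $1$ for $t\ge T-\tau$. We may assume that $\tau>0$. Since the nonlinearity also acts near the two ends, we replace $v_0,v_1$ by the solutions $u^0,u^1$ of $Pu+f(u)=0$ with the same data, and let $\tilde v_0,\tilde v_1$ be the solutions of $Pv=0$ that have the state of $u^0$ at time $\tau$ and the state of $u^1$ at time $T-\tau$. On $[\tau,T-\tau]$ put $v=(1-\phi)\tilde v_0+\phi\tilde v_1$. Then $Pv\in L^\infty L^2$ and $f(v)\in L^1L^2$, so the force $k=Pv+f(v)$, extended by zero, steers $U_0$ to $U_1$. By \eqref{E:lin} and \eqref{E:lip}, the solution depends continuously on the force in $L^1L^2$. We approximate $k$ in that norm by elements of $L^2((\tau,T-\tau)\times M)\subset\HH$, and the theorem follows. \qed

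\section{Applications}
\subsection{Approximate null controllability}
\begin{theorem}
Let $M$ be a closed manifold or a convex domain, and let $\omega$ be any non-empty open subset. Assume Condition \ref{C:f} and $zf(z)\ge0$. For any $U_0\in X$, $s<1$ and $\delta>0$ there are $T>0$ and $h\in L^2_\omega$ such that $\|\UU_T(U_0,h)\|_{H^s\times H^{s-1}}<\delta$.
\end{theorem}
\begin{proof}
An equilibrium satisfies $\|(u_*,0)\|_X^2+\int_Mu_*f(u_*)=0$, so it is zero. It remains to apply Theorem \ref{T:A}.
\end{proof}

\subsection{Irreducibility under a localized random force}
\begin{theorem}
Under the hypotheses of Theorem \ref{T:B}, let $T>T_0$ and let $h$ be a random variable whose law has full support in $L^2_\omega$. Then, for any $U_0\in X$, the law of $\UU_T(U_0,h)$ has full support in $X$.
\end{theorem}
\begin{proof}
The preimage of an open ball under $\UU_T(U_0,\cdot):L^2_\omega\to X$ is open by Lemma \ref{L:wp} and non-empty by Theorem \ref{T:B}.
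\end{proof}

\section{Averaging of the nonlinearity}\label{S:av}
Here we prove Proposition \ref{P:av}. Let $N=\lfloor\e/m\rfloor$, and let $(b_j,e_j,\rho_j)$, $j\le N$, be independent copies of $(b,e,\rho)$. For $w\in Y$, set
\begin{gather*}
v=A\sum_jb_j,\qquad S=\sum_j\rho_j,\qquad R[w]=f(w+v)-f(w)+A\sum_je_j,\\
R_j=f(w+Ab_j)-f(w)+Ae_j,\qquad D=R[w]-\sum_jR_j.
\end{gather*}

\medskip\textbf{Step 1.} Since $\rho\le1$ and $N\E\rho\le C\e$, expanding the power gives $\E S^k\le C_k\e$ at every point, for every integer $k\ge1$. By (i) and Condition \ref{C:f},
$$
|R|\le C\Lambda S(1+S)^{p-1},\qquad|D|\le C\Lambda(1+S)^{p-1}\sum_{i\ne j}\rho_i\rho_j.
$$
For the second bound, take the index $j$ with the largest $\rho_j$, compare $f(w+v)$ with $f(w+Ab_j)$, and use $|b_i|\le C\rho_i\rho_j$ for $i\ne j$. By independence, $\E[\rho_1\rho_2(1+S)^k]\le C_km^2$. As $\sum_{i\neq j}\rho_i\rho_j\le S^2$, it follows that
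\begin{equation}\label{E:mom}
\E|R|\le C\e\Lambda,\quad\E|R|^2\le C\Lambda^2,\quad\E|D|\le C\e^2\Lambda,\quad\E|D|^2\le C\e^2\Lambda^2.
\end{equation}

\medskip\textbf{Step 2.} For fixed $r$, consider the map $G\mapsto\E R[w]$, where $w$ is the solution with data $(U_0,g-G)$. It is continuous and compact on $L^2(Q)$, by Lemma \ref{L:wp} and because $w\mapsto\E R[w]$ is a superposition operator with growth $|w|^{p-1}$. Since $\e A\le\e^{1-1/p}$,
$$
\|\E R[w]\|\le C\e\|\Lambda\|\le C_1\bigl(1+\e^{1-1/p}\|w\|_Y^{p-1}\bigr).
$$
For $\e\le\e_0(U_0,g)$ the map preserves the ball of radius $2C_1$. Schauder's theorem gives a fixed point $G_r$, with solution $w_r$.

Along a subsequence, $G_r\wto G$, $m^{-1}\E e\wto\bar e$ and $w_r\to w$ in $Y$, where $w$ has data $(U_0,g-G)$. The moment bounds give $\E R[w_r]-\E R[w]\to0$ in $L^1L^2$. From now on $R=R[w]$, so that $\E R\wto G$.

Approximate $w$ in $Y$ by continuous functions, and use \eqref{E:cont} together with $\E|b|^{1/2}\le Cm$. Then (iii), and (ii) with dominated convergence, give
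\begin{equation}\label{E:single}
m^{-1}\E R_1\wto\MM\Phi_{w,A}+A\bar e,\qquad\lim_{\eta\to0}\limsup_{r\to0}m^{-1}\E[R_1]_\eta^2=0.
\end{equation}
Since $\E R=N\E R_1+\E D$ and $Nm\to\e$, assertion (a) follows from \eqref{E:mom}.

\medskip\textbf{Step 3.} We now choose the realizations. Deleting the $j$th copy changes $R$ by at most $C\Lambda(1+S)^{p-1}\rho_j$. For $\zeta\in L^\infty(Q)$, the Efron--Stein inequality \cite[Theorem 3.1]{BLM}, the Cauchy--Schwarz inequality and \eqref{E:rho} give
\begin{align*}
\operatorname{Var}\int_Q\zeta R&\le C_\zeta N\,\E\Bigl(\int_Q\Lambda(1+S)^{p-1}\rho_1\Bigr)^2\\
&\le C_\zeta Nm\int_Q\Lambda^2\,\E\bigl[(1+S)^{2p-2}\rho_1\bigr]\le C_\zeta m\|\Lambda\|^2\to0.
\end{align*}
Next, $[\cdot]_\eta$ is a Hilbert seminorm and the $R_j$ are independent. By \eqref{E:mom} and \eqref{E:single}, we can fix $\eta>0$ such that, for small $r$,
$$
\E[R-\E R]_\eta^2\le2N\E[R_1]_\eta^2+C\E\|D\|^2\le C\e^2\|\Lambda\|^2.
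$$
The quantities $\E\|R\|^2$ and $\E\|v\|_{L^{2p}(Q)}^{2p}$ are bounded in $r$, and $\|\E R-G\|\le C\e\|\Lambda\|$. Use Markov's inequality and a countable dense set of functions $\zeta$. We can then select one realization for each $r$ so that
$$
R-G\wto0,\qquad[R-G]_\eta\le C\e\|\Lambda\|,\qquad\sup_r\|v\|_{L^{2p}(Q)}<\infty.
$$
Let $h\in L^2_\omega$ be the minimizer in \eqref{E:semi} for $R-G$, and put $g_0=h+G-R$. Then
\begin{equation}\label{E:res}
g_0\wto0\ \text{ in }L^2(Q),\qquad\|\sS g_0\|_X\le C\e\|\Lambda\|.
\end{equation}

\medskip\textbf{Step 4.} Set $k=h+A\sum_j(Pb_j-e_j)$, and let $u$ be the solution with data $(U_0,g+k)$. The function $\xi=u-v-w$ has zero initial data and solves
$$
P\xi=g_0-\bigl(f(w+v+\xi)-f(w+v)\bigr).
$$
By \eqref{E:lin} and \eqref{E:res}, the solution $\xi_0$ of $P\xi_0=g_0$ with zero data tends to zero in $Y$. Let $n(t)$ be the norm of $\xi$ in $L^p(0,t;L^{2p})$. As long as $n(t+\delta)\le1$, estimates \eqref{E:lin}, \eqref{E:lip} and H\"older's inequality in time give
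$$
n(t+\delta)\le n(t)+\|\xi_0\|_Y+C'\delta^{1/p-1/\bar p}\,n(t+\delta),
$$
with $C'$ independent of $r$. Fix $\delta$ so that the last coefficient is at most $1/2$. A continuity argument over finitely many intervals shows that $n(T)\to0$. Hence $f(w+v+\xi)-f(w+v)\to0$ in $L^1L^2$. Since $v$ vanishes near $t=T$,
$$
\UU_T(U_0,g+k)-\UU_T(U_0,g-G)=\sS g_0+o(1)\quad\text{in }X.
$$
With \eqref{E:res}, this proves (b). \qed

\section{Construction of the packets}\label{S:con}
Removable families form a linear space, closed for the seminorm $\limsup m^{-1/2}\|g\|$. A complex family is called removable if its real and imaginary parts are. We use two criteria.
\begin{enumerate}
\item[(R1)] A family $g=Pv+h$ is removable if $v\in C_0^\infty((0,T),H^2\cap H_0^1)$, $h\in L^2_\omega$ and $\|g\|+\|h\|=O(m^{1/2})$.
\item[(R2)] A family $g$ is removable if $|g|\le C\rho$ and $|g(t)-g(t')|\le\varpi(|t-t'|)\rho$, with a modulus of continuity $\varpi$ independent of $r$.
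\end{enumerate}
The first holds because $\sS Pv=0$. For the second, cut off and mollify in time, so that $|g_{tt}|\le C\rho$. Write $g=P\aA^{-1}g-\aA^{-1}g_{tt}$. At each time, $m^{-1/2}g_{tt}$ is bounded in $L^2(M)$ and tends to zero in $L^1(M)$. As $\aA^{-1}$ is compact, $\|\aA^{-1}g_{tt}\|=o(m^{1/2})$, and (R1) applies.

A point of a ray is \emph{regular} if it is not an endpoint, a reflection point or a self-intersection. The $\delta$-neighborhood of the finitely many other points contributes $O(\delta m)$ to $\int_M\rho$. In checking (ii) and (iii), we may therefore restrict attention to thin tubes around compact arcs of regular points.

\subsection{Proof of Lemma \ref{L:opt}}
\textbf{Step 1.} We recall the construction of Gaussian beams with reflections; see \cite{Ral} and \cite[Section 7]{KS}. Surround each smooth arc of $\gamma$ by a thin immersed tube with Fermi coordinates $(s,y)$. On the tubes there are smooth complex functions $\varphi,a$ such that
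\begin{gather*}
\varphi=s+\Theta_s(y)+O(|y|^3),\qquad\Im\varphi\ge c_1|y|^2,\quad c_1>0,\\
\nabla\varphi\cdot\nabla\varphi-1=O(|y|^5),\qquad2\nabla\varphi\cdot\nabla a+a\Delta\varphi=O(|y|^3),
\end{gather*}
where $\Theta_s$ is a complex quadratic form. The amplitude $a$ is non-zero on $\gamma$ and vanishes near the lateral boundary of the tubes. At one interior point $s=\sigma$, the form $\Theta_\sigma$ can be prescribed, subject to $\Im\Theta_\sigma>0$. The Taylor coefficients in $y$ solve ordinary differential equations, so everything depends smoothly on $\gamma$, $\sigma$ and $\Theta_\sigma$.

At a reflection, the incident and reflected phases agree on $\partial M$ and the amplitudes are opposite there, to any prescribed order. Only finite jets along $\gamma$ matter above, and $\gamma$ is transversal to $\partial M$. So we can make this matching exact.

We multiply $a$ by a smooth function of $s$ which is positive exactly on $(0,L)$ and equals $1$ except on two short end pieces. For thin tubes, this spoils the transport equation only inside $\omega$. Put
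$$
\lambda=r^{-2},\qquad\ell=\Re\varphi,\qquad\varrho=e^{-\lambda\Im\varphi},\qquad\Xi=\Im\Theta_s.
$$
We may assume that $-L<\ell<2L$. For $\chi\in C_0^\infty(\R)$, let $\tilde\chi$ be an almost analytic extension supported over the support of $\chi$. For an integer $j\ge1$, define
$$
b_j^\pm[\chi]=a\,e^{ij\lambda(\varphi\mp t)}\tilde\chi(t\mp\varphi),
$$
adding the contributions of all tubes through a given point. This function vanishes on $\partial M$. For a holomorphic function $H$,
$$
P\bigl(aH(t\mp\varphi)\bigr)=a(1-\nabla\varphi\cdot\nabla\varphi)H''\pm(2\nabla\varphi\cdot\nabla a+a\Delta\varphi)H'+(\aA a)H.
$$
In our case the additional terms contain $\bar\partial\tilde\chi$ or its derivatives, and vanish to infinite order at $y=0$. Since $|y|^k\varrho^{1/2}\le C_kr^k$, on each tube
\begin{align}
b_j^\pm[\chi]&=a\,\chi(t\mp s)\varrho^je^{ij\lambda(\ell\mp t)}+O(r\varrho^{1/2}),\label{E:b}\\
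Pb_j^\pm[\chi]-h&=(\aA a)\,\chi(t\mp s)\varrho^je^{ij\lambda(\ell\mp t)}+O(r\varrho^{1/2}).\label{E:Pb}
\end{align}
Here $h\in L^2_\omega$ comes from the end pieces, and $|h|\le C\lambda\rho$.

\medskip\textbf{Step 2.} Define
$$
b=\Re\sum_\pm\bigl(e^{i\theta_\pm}b_1^\pm[\chi_\pm]+c\,e^{2i\theta_\pm}b_2^\pm[\chi_\pm]\bigr),
$$
and let $e$ be the same combination of the functions \eqref{E:Pb}. Then $Pb-e\in L^2_\omega$ and $\E e=0$. Property (i) holds because $\varrho^{1/2}\le C\rho^2$.

Near a regular arc only one tube contributes, up to exponentially small terms. In $\E\int_Q\Phi(t,x,b)$, shift $\theta_\pm$ by $\lambda(\ell\mp t)$ and replace $y$ by $ry$. Then \eqref{E:b} and dominated convergence give (iii) with the stated profile.

\medskip\textbf{Step 3.} It remains to check (ii). Fix $\gamma,\theta$ and a regular arc. By \eqref{E:b}, up to an error $o(m^{1/2})$ in $L^2$, $\Phi(t,x,b)$ is a continuous function of $t,s,\varrho$ and the two angles $\lambda(\ell\mp t)$. This function is $O(\varrho)$ and vanishes unless $4L<t<T-4L$. Its quotient by $\varrho^{1/2}$ is continuous up to $\varrho=0$. By the Stone--Weierstrass theorem, it suffices to show that
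\begin{equation}\label{E:model}
g=\phi(t,s)\,\varrho^\alpha\,e^{i\lambda(j(\ell-t)+k(\ell+t))},\qquad\alpha>0,\quad j,k\in\mathbb Z,
\end{equation}
is removable. Here $\phi$ is smooth and compactly supported in the product of $(3L,T-3L)$ and a regular arc, and a fixed cut-off in $y$ is understood. By \eqref{E:Pb}, this will also cover $e$.

If $j=k=0$, we use (R2). If $jk\neq0$, then $Pg=4jk\lambda^2g+O(\lambda^{3/2}\rho)$, and we use (R1) with $v=g/(4jk\lambda^2)$.

By conjugation and exchange of the two directions, only the case $j>0$, $k=0$ is left. By approximation, we may assume that $\phi=\chi(t-s)\beta(s)$, with $\chi\in C_0^\infty((2L,T-3L))$. Split $\beta$, by a partition of unity with bounded overlap, into pieces supported in intervals of length $\delta$.

For a piece $\beta_\sigma$ centered at $\sigma$, take another Gaussian beam along $\gamma$. Choose it with amplitude $1$ at $\gamma(\sigma)$ and with quadratic form $\Re\Theta_\sigma+i(\alpha/j)\Im\Theta_\sigma$ there. Let $b'$ be the function $b_j^+[\chi]$ built from this beam. On the support of $\beta_\sigma$, the exponents in $b'$ and in \eqref{E:model} differ by $O(\lambda\delta|y|^2+\lambda|y|^3)$, and both functions have Gaussian decay. Hence
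$$
\Bigl|g-\sum_\sigma\beta_\sigma b'\Bigr|\le C(\delta+r)\rho,
$$
with $C$ independent of $\delta$.

Let $\beta_1(s)=\int_0^s\beta_\sigma$. This function is constant near each reflection, so for thin tubes $v=i\beta_1b'/(2j\lambda)$ vanishes on $\partial M$. It is also supported in $0<t<T$. By \eqref{E:Pb} and the product rule,
$$
Pv=\beta_\sigma b'+h'+O(r\rho),\qquad h'\in L^2_\omega,\quad|h'|\le C\rho.
$$
So $\beta_\sigma b'$ is removable by (R1). Letting $\delta\to0$, we see that $g$ is removable. \qed

\subsection{Proof of Lemma \ref{L:slow}}
\textbf{Step 1.} Let $D=D_{\gamma,s}:\R^{2d-2}\to\dot\gamma(s)^\perp$ be the normal component of $\partial\pi/\partial\gamma$. It is surjective. Let $\psi\in C_0^\infty(\R^{2d-2})$ have vanishing moments up to order $d+2$, and define $W=W_{\gamma,s}$ by
$$
\widehat W(\xi)=|\xi|^{-2}\widehat\psi(D^T\xi).
$$
Then $-\Delta_yW=D_*\psi$, the image of the density $\psi$ under $D$. The derivatives of $\widehat W$ up to order $d$ are integrable, so $|W|\le C(1+|y|)^{-d}$. Thus $\int|W|^{p-1}W\dd y$ is continuous in $(\gamma,s)$ on each piece.

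Consider the space of functions $W_0\in C_0^\infty(\R^{d-1})$ with vanishing moments up to order $d+2$. The functional $\int|W_0|^{p-1}W_0$ does not vanish identically on it. Otherwise, by differentiation, $|W_0|^{p-1}$ would annihilate the space and so be a polynomial, which is impossible for $W_0\ne0$.

Choose $W_0$ with a non-zero value. At $(\gamma_0,s_0)$, split $\R^{2d-2}$ into $\ker D$ and a complement. Take for $\psi$ the product of $(-\Delta W_0)\circ D$ and a bump function on $\ker D$, normalized so that $D_*\psi=-\Delta W_0$. Then $\psi$ has the required vanishing moments, and $W_{\gamma_0,s_0}=W_0$.

\medskip\textbf{Step 2.} Let $k$ be the force in the statement, and set $b=\aA^{-1}k$ and $e=b_{tt}$. We claim that $|b|\le C\rho^2$. Time derivatives of $b$ have the same form as $b$, so the claim gives (i). It also gives (ii) by (R2): the increments of $\Phi(t,x,b)$ in time are bounded both by $C\rho^2$ and by a fixed modulus of continuity, hence by their geometric mean.

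The Green function of $\aA$ satisfies, up to the boundary, the standard bounds
$$
|\GG(x,x')|\le C\dist(x,x')^{1-d},\qquad|\nabla_{x'}^j\GG(x,x')|\le C_j\dist(x,x')^{2-d-j},\quad j\ge1.
$$
For this estimate, reparametrize each smooth arc so that its interval does not depend on the ray. Then $b(t,x)=\int I(s)\dd s$, where
$$
I(s)=r^{-d-1}\int\psi\Bigl(\frac{\gamma'-\gamma}r\Bigr)\phi(t,\gamma',s)\,\GG(x,\gamma'(s))\dd\gamma'
$$
and $\phi$ has bounded derivatives in $\gamma'$. Put $\delta(s)=\dist(x,\gamma(s))$, and fix a large constant $C_0$.

If $\delta(s)\ge C_0r$, Taylor's formula in $\gamma'$ and the vanishing moments give
$$
|I(s)|\le Cr^{-d-1}r^{2d-2}r^{d+3}\delta(s)^{-2d-1}=Cr^{2d}\delta(s)^{-2d-1}.
$$
The set $\{s:\delta(s)\le\tau\}$ has measure $O(\tau)$. So these values of $s$ contribute at most $C\rho(x)^2$.

The other values of $s$ occur only if $\dist(x,\gamma)<C_0r$. For them, write $\psi$ as the divergence of a compactly supported field and integrate by parts once. By \eqref{E:dens}, their contribution is at most
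$$
Cr^{-d}\,r^{d-1}\int_{\dist(x,x')\le Cr}\dist(x,x')^{1-d}\dd x'\le C.
$$
This proves the claim.

\medskip\textbf{Step 3.} Fix $t$ and a regular point $\gamma(s)$. Take normal coordinates there and dilate them by $1/r$. In these coordinates $r^2k$ is bounded, by \eqref{E:dens}. Substituting $\gamma'=\gamma+r\gamma''$ and $s'=s+rs''$ in the definition of $\pi_*$, we see that it converges weakly to $\kappa\chi\,(D_*\psi)(y)$.

By elliptic estimates, the dilated functions $b$ are precompact for locally uniform convergence. Any limit differs from $\kappa\chi W(y)$ by a bounded harmonic function on $\R^d$. By Step 2, this function tends to zero as $|y|\to\infty$, so it vanishes. Therefore
$$
b\bigl(t,\exp_{\gamma(s)}(ry)\bigr)\to\kappa\chi W_{\gamma,s}(y).
$$
The bound on the profile and property (iii) now follow from (i) and dominated convergence. \qed

\addcontentsline{toc}{section}{References}
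\begin{thebibliography}{99}

\bibitem{AS}
A.~Agrachev and A.~Sarychev.
\newblock Navier--Stokes equations: controllability by means of low modes forcing.
\newblock {\em J. Math. Fluid Mech.}, 7:108--152, 2005.

\bibitem{AB}
S.~Alinhac and M.~S. Baouendi.
\newblock A non uniqueness result for operators of principal type.
\newblock {\em Math. Z.}, 220:561--568, 1995.

\bibitem{BLR}
C.~Bardos, G.~Lebeau, and J.~Rauch.
\newblock Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary.
\newblock {\em SIAM J. Control Optim.}, 30:1024--1065, 1992.

\bibitem{BSS}
M.~D. Blair, H.~F. Smith, and C.~D. Sogge.
\newblock Strichartz estimates for the wave equation on manifolds with boundary.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1817--1829, 2009.

\bibitem{BLM}
S.~Boucheron, G.~Lugosi, and P.~Massart.
\newblock {\em Concentration Inequalities}.
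\newblock Oxford University Press, 2013.

\bibitem{BDP}
R.~Buffe, A.~Duca, and H.~Parada.
\newblock Saturation on compact manifolds via Stone--Weierstrass type theorem, and forced nonlinear PDEs.
\newblock arXiv:2610.29914, 2026.

\bibitem{CFS}
I.~P. Cornfeld, S.~V. Fomin, and Ya.~G. Sinai.
\newblock {\em Ergodic Theory}.
\newblock Springer, 1982.

\bibitem{DLZ}
B.~Dehman, G.~Lebeau, and E.~Zuazua.
\newblock Stabilization and control for the subcritical semilinear wave equation.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 36:525--551, 2003.

\bibitem{FO}
A.~Feizmohammadi and L.~Oksanen.
\newblock An inverse problem for a semi-linear elliptic equation in Riemannian geometries.
\newblock {\em J. Differential Equations}, 269:4683--4719, 2020.

\bibitem{JL1}
R.~Joly and C.~Laurent.
\newblock Stabilization for the semilinear wave equation with geometric control condition.
\newblock {\em Anal. PDE}, 6:1089--1119, 2013.

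\bibitem{JL2}
R.~Joly and C.~Laurent.
\newblock Decay of semilinear damped wave equations: cases without geometric control condition.
\newblock {\em Ann. H. Lebesgue}, 3:1241--1289, 2020.

\bibitem{KS}
C.~Kenig and M.~Salo.
\newblock The Calder\'on problem with partial data on manifolds and applications.
\newblock {\em Anal. PDE}, 6:2003--2048, 2013.

\bibitem{KLU}
Y.~Kurylev, M.~Lassas, and G.~Uhlmann.
\newblock Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations.
\newblock {\em Invent. Math.}, 212:781--857, 2018.

\bibitem{LL1}
C.~Laurent and C.~Loyola.
\newblock Global propagation of analyticity and unique continuation for semilinear waves.
\newblock arXiv:2407.02866, 2024.

\bibitem{LL2}
C.~Laurent and C.~Loyola.
\newblock Global propagation of analyticity and unique continuation for semilinear conservative PDEs.
\newblock {\em Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, Expos\'e III, 2025. arXiv:2602.11240.

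\bibitem{LLZ}
Z.~Liao, Q.~L\"u, and X.~Zhang.
\newblock Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk.
\newblock arXiv:2610.25327, 2026.

\bibitem{Ner}
V.~Nersesyan.
\newblock Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:901--915, 2010.

\bibitem{Ral}
J.~Ralston.
\newblock Gaussian beams and the propagation of singularities.
\newblock In {\em Studies in Partial Differential Equations}, MAA Stud. Math. 23, pages 206--248, 1982.

\bibitem{Rau}
J.~Rauch.
\newblock {\em Hyperbolic Partial Differential Equations and Geometric Optics}.
\newblock American Mathematical Society, 2012.

\bibitem{Rob}
L.~Robbiano.
\newblock Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques.
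\newblock {\em Comm. Partial Differential Equations}, 16:789--800, 1991.

\bibitem{Tat}
D.~Tataru.
\newblock Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem.
\newblock {\em Comm. Partial Differential Equations}, 20:855--884, 1995.

\end{thebibliography}
\end{document}
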